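\documentclass[a4paper,10pt]{article}
\usepackage{geometry}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\dist}{dist}

\title{An Approximate Version of Guenin's Theorem\\ for Every Excluded Odd Minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Guenin proved that in a signed graph with no odd $K_5$-minor, the minimum weight of a set of edges meeting all odd cycles equals the maximum value of a fractional packing of odd cycles. Equality can fail when only a larger odd clique is excluded, and it appears to have been open whether the two quantities then stay within a bounded factor of each other.

We prove that excluding an odd $K_t$-minor keeps their ratio in $O(\log t)$, while every signed graph with an odd $K_t$-minor has weights for which the ratio is $\Omega(\log t)$. The upper bound also holds for sets of vertices, and gives $O(\log t)$-approximation algorithms for weighted Min-UnCut and Odd Cycle Transversal on odd $K_t$-minor free graphs. The proof rests on a metric variant of Steiner's use of maximal connected bipartite subgraphs.
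\end{abstract}

\section{Introduction}
A \emph{signed graph} is a finite loopless multigraph in which every edge is declared odd or even. Ordinary graphs are regarded as signed graphs with all edges odd. The \emph{parity} of a walk or cycle is the parity of its number of odd edges, counted with multiplicity, and a signed graph is \emph{bipartite} if it has no odd cycle. By a \emph{coloring} we mean a map $c$ from a set of vertices to $\mathbb{Z}_2$. An edge or a walk with colored ends $u,v$ \emph{agrees} with $c$ if its parity is $c(u)+c(v)$, and \emph{breaks} $c$ otherwise. Thus a signed graph is bipartite exactly if all its edges agree with some coloring.

An \emph{odd $K_t$-expansion} consists of vertex-disjoint trees $T_1,\ldots,T_t$ and a coloring $c$ of their vertices, such that all edges of the trees agree with $c$ and any two of the trees are joined by an edge that breaks $c$. A signed graph containing one is said to have an \emph{odd $K_t$-minor}.

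For a signed graph $G$ and weights $w:E(G)\to\mathbb{R}_{\ge0}$, let $\tau(G,w)$ be the minimum weight of a set of edges meeting every odd cycle. Computing it is the \emph{Min-UnCut} problem, the complement of Max-Cut. Let $\tau^*(G,w)$ be the minimum of $\sum_e w(e)x(e)$ over all $x:E(G)\to\mathbb{R}_{\ge0}$ which sum to at least $1$ on every odd cycle. By duality, $\tau^*(G,w)$ is the maximum value of a fractional packing of odd cycles with capacities $w$. We write $\gap(G)$ for the least $\gamma\ge1$ such that $\tau(G,w)\le\gamma\,\tau^*(G,w)$ for all $w$. Confirming a conjecture of Seymour~\cite{seymour} in the case of signed graphs, Guenin determined when the two parameters always coincide.

\begin{theorem}[Guenin~\cite{guenin}]\label{thm:guenin}
A signed graph $G$ satisfies $\gap(G)=1$ if and only if it has no odd $K_5$-minor.
\end{theorem}

This raises the question of what remains true for larger cliques.

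\begin{question}\label{question}
Is $\gap(G)$ bounded by a function of $t$ for all signed graphs $G$ with no odd $K_t$-minor? If so, how fast must this function grow?
\end{question}

For arbitrary $n$-vertex graphs, Garg, Vazirani and Yannakakis~\cite{gvy} proved that the gap is $O(\log n)$. Semidefinite programming approximates Min-UnCut within $O(\sqrt{\log n})$~\cite{acmm}, and according to a recent preprint~\cite{openai} every constant factor is NP-hard to achieve. For graphs excluding $K_t$ as an \emph{ordinary} minor, Alev and Lau~\cite{alev} bounded the gap by $O(t)$. They use random partitions into clusters of small diameter, which go back to Klein, Plotkin and Rao~\cite{kpr}. With the optimal partitions of Conroy and Filtser~\cite{conroy}, their argument gives $O(\log t)$.

Such partitions are not available for odd minors, since even the odd $K_3$-minor free graphs include all bipartite expanders. Demaine, Hajiaghayi and Kawarabayashi~\cite{dhk} gave approximation algorithms for several other problems on odd minor free graphs. We have not seen Question~\ref{question} posed in print, but to our knowledge no bound depending only on $t$ was known for any $t\ge6$.

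Here we answer both parts of the question. In fact, the order of the largest odd clique minor determines the gap of every single signed graph up to an absolute constant.

\begin{theorem}\label{thm:main}
There are constants $c_1,c_2>0$ such that the following hold for every integer $t\ge3$ and every signed graph $G$.
\begin{enumerate}[(i)]
\item If $G$ has no odd $K_t$-minor, then $\gap(G)\le c_1\ln t$.
\item If $G$ has an odd $K_t$-minor, then $\gap(G)\ge c_2\ln t$.
\end{enumerate}
\end{theorem}

Part (ii) comes from a standard random construction. Part (i) is a special case of the following rounding statement, which treats vertices and edges together.

\begin{theorem}\label{thm:round}
Let $t\ge3$, let $G$ be a signed graph with no odd $K_t$-minor, and let $x:V(G)\cup E(G)\to\mathbb{R}_{\ge0}$ sum to at least $1$ over the vertices and edges of each odd cycle. Then there is a random set $F\subseteq V(G)\cup E(G)$ which meets every odd cycle and satisfies
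\[
\mathbb{P}(z\in F)\le 3360\,(\ln t)\,x(z)\qquad\text{for all }z\in V(G)\cup E(G).
\]
\end{theorem}

The idea behind the proof, given in Section~\ref{sec:proof}, is taken from Steiner's reduction~\cite{steiner} of the Odd Hadwiger's conjecture to Hadwiger's conjecture, up to a factor of $2$. He observed that a \emph{maximal} connected bipartite induced subgraph can be reached from each of its neighbors with either parity. We choose a $2$-connected bipartite subgraph that is maximal subject to having no short parity-breaking path. Unless it separates two given branch sets, maximality lets us join them with either parity, by a path whose surroundings are covered by three bipartite sets. This is the content of Lemmas~\ref{lem:link} and~\ref{lem:extend}, the new part of the proof. Parity-breaking paths and bipartite blocks already appear in the work of Geelen, Gerards, Reed, Seymour and Vetta~\cite{geelen}, and Steiner~\cite{steiner2} also builds odd clique minors one branch set at a time.

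The remaining steps adapt known methods for minor free graphs. Lemma~\ref{lem:partition} is modeled on the buffered cop decomposition of Chang, Conroy, Le, Milenkovi\'c, Solomon and Than~\cite{chang}, which builds on~\cite{abraham,andreae}. Lemma~\ref{lem:cover} and the final rounding follow Conroy and Filtser~\cite{conroy}, using the random shifts of~\cite{mpx}. Since those results concern clusters of bounded diameter and ours do not, we give full proofs.

We record two consequences. \emph{Odd Cycle Transversal} is the variant of Min-UnCut in which vertices are deleted instead of edges.

\begin{corollary}\label{cor:alg}
Weighted Min-UnCut and weighted Odd Cycle Transversal have randomized polynomial-time algorithms with expected approximation ratio $O(\log t)$ on signed graphs with no odd $K_t$-minor. The polynomial does not depend on $t$.
\end{corollary}

\begin{corollary}\label{cor:frac}
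Let $t\ge3$ and $g\ge6720\ln t$. Every graph with no odd $K_t$-minor and no odd cycle of length less than $g$ has fractional chromatic number at most $2+O((\log t)/g)$.
\end{corollary}

\section{Proof of Theorem~\ref{thm:round}}\label{sec:proof}
In all lemmas of this section, $G$ is a signed graph with edge lengths $\ell:E(G)\to[0,1]$ in which \emph{every odd cycle has length at least $15$}. Lengths, distances and shortest paths refer to $\ell$, and a path may consist of one vertex. Every odd closed walk contains the edges of an odd cycle, so
\begin{equation}\label{eq:parity}
\text{two walks of length at most $7$ with the same ends have the same parity.}
\end{equation}

We call a vertex set connected or bipartite if the subgraph it induces is, and we write $N(D)$ for the set of vertices outside $D$ with a neighbor in $D$. A non-empty set $S$ is \emph{$r$-small} if any two of its vertices are joined by a path of length at most $r$ in $G[S]$. If an $r$-small set meets an $r'$-small set, their union is $(r+r')$-small.

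For $W\subseteq D\subseteq V(G)$, we say that $W$ is \emph{$m$-tame in $D$} if there are at most $m$ bipartite sets such that every $3$-small subset of $D$ meeting $W$ is contained in one of them. This property passes to subsets of $W$.

\begin{lemma}\label{lem:tame}
Let $W\subseteq D\subseteq V(G)$.
\begin{enumerate}[(i)]
\item If $W$ is $m$-tame in $D$ and $W'$ is $m'$-tame in $D\setminus W$, then $W\cup W'$ is $(m+m')$-tame in $D$.
\item If $W$ has a coloring $c$ that is broken by no path in $G[D]$ of length at most $7$ with both ends in $W$, then $W$ is $1$-tame in $D$.
\item The vertex set of a shortest path of $G[D]$, or of a path of length at most $7$ in $G[D]$, is $1$-tame in $D$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), note that a subset of $D$ meeting $W\cup W'$ either meets $W$, or lies in $D\setminus W$ and meets $W'$.

For (ii), it suffices to show that the set $U$ of vertices at distance at most $3$ from $W$ in $G[D]$ is bipartite. For $v\in U$, fix a path $R_v$ in $G[D]$ of length at most $3$ from a vertex $y_v\in W$ to $v$, and let $c'(v)$ be $c(y_v)$ plus the parity of $R_v$. Suppose an edge $uv$ of $G[U]$ breaks $c'$. Together with $R_u$ and $R_v$, it forms a walk of length at most $7$ from $y_u$ to $y_v$ that breaks $c$. By \eqref{eq:parity}, a shortest path from $y_u$ to $y_v$ in $G[D]$ breaks $c$ too, a contradiction.

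For (iii), color the given path so that its edges agree with the coloring. If two of its vertices are at distance at most $7$ in $G[D]$, then the subpath between them has length at most $7$. So by \eqref{eq:parity}, part (ii) applies.
\end{proof}

The next lemma contains the maximality argument.

\begin{lemma}\label{lem:link}
Let $T,T'$ be vertex-disjoint trees in $G$ whose edges agree with a coloring $c$, and let $D$ be a set of vertices outside $T\cup T'$. Call a path from $T$ to $T'$ with all internal vertices in $D$ a \emph{link}. Then at least one of the following holds:
\begin{itemize}
\item some link breaks $c$, and its set of internal vertices is $3$-tame in $D$;
\item the set $B$ of all internal vertices of links is $1$-tame in $D$.
\end{itemize}
\end{lemma}
\begin{proof}
Form a signed graph $G'$ from $G[D]$ by adding two vertices $a,b$ and an even edge $e=ab$. For every edge $uv$ with $u\in V(T)$ and $v\in D$, add an edge $av$ whose parity is that of $uv$ plus $c(u)$. Do the same for $T'$ and $b$. The cycles of $G'$ through $e$ correspond to the links with at least one internal vertex, and the odd ones correspond to those that break $c$.

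Call a subgraph $Y$ of $G'$ \emph{admissible} if
\begin{itemize}
\item $Y$ contains $e$, and is either $2$-connected or just the edge $e$ with its ends, and
\item $Y$ has a coloring that is broken by no edge of $Y$, and by no path in $G[D]$ of length at most $7$ with both ends in $Y$.
\end{itemize}
The edge $e$ is admissible. Choose an admissible $Y$ whose vertex set is maximal, and put $W:=V(Y)\cap D$. By Lemma~\ref{lem:tame}(ii), $W$ is $1$-tame in $D$. If $B\subseteq W$, we have the second outcome.

Otherwise some cycle through $e$ has a vertex outside $Y$. This cycle contains a path $R$ with distinct ends in $Y$ whose interior is non-empty and lies in $D\setminus W$. Keeping the first and last edges of $R$, we may replace its interior by a shortest path of $G[D\setminus W]$. Then $Y':=Y\cup R$ is $2$-connected, and $V(Y')\cap D$ is $2$-tame in $D$ by Lemma~\ref{lem:tame}. By the maximality of $Y$, the graph $Y'$ is not admissible.

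If $Y'$ has an odd cycle, put $Y'':=Y'$. If not, take a coloring with which all edges of $Y'$ agree. It is broken by a path in $G[D]$ of length at most $7$ with both ends in $Y'$. Cut this path at its vertices in $Y'$. One of the resulting subpaths $R'$ breaks the coloring, and we put $Y'':=Y'\cup R'$. In both cases $Y''$ is $2$-connected and has an odd cycle $C$, and $V(Y'')\cap D$ is $3$-tame in $D$ by Lemma~\ref{lem:tame}.

It remains to find an odd cycle through $e$ in $Y''$, as the corresponding link gives the first outcome. If $e\in E(C)$, we take $C$. Otherwise Menger's theorem gives two disjoint paths in $Y''$ from $\{a,b\}$ to $C$, each meeting $C$ only in its last vertex. These two vertices divide $C$ into two arcs of different parity. One of the arcs forms an odd cycle with the two paths and $e$.
\end{proof}

\begin{lemma}\label{lem:extend}
Let $D\subseteq V(G)$ be non-empty and connected. Let $T_1,\ldots,T_k$, where $k\ge0$, form an odd $K_k$-expansion in $G-D$ in which every tree has a neighbor in $D$. Then there is a non-empty connected set $W\subseteq D$, which is $(3k+1)$-tame in $D$, such that one of the following holds:
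\begin{enumerate}[(i)]
\item some spanning tree of $G[W]$ forms an odd $K_{k+1}$-expansion with $T_1,\ldots,T_k$;
\item for some $j$, all neighbors of $T_j$ in $D$ belong to $W$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $c$ be the coloring of the expansion. We grow a tree $T$ in $G[D]$, always extending $c$ so that the edges of $T$ agree with it. Initially $T$ is a single vertex, which is $1$-tame in $D$. For $j=1,\ldots,k$ in turn, apply Lemma~\ref{lem:link} to $T$, $T_j$ and $D\setminus V(T)$.

In the first outcome, add the link to $T$, except for its end in $T_j$ and its last edge. That edge now joins $T$ to $T_j$ and breaks $c$. By Lemma~\ref{lem:tame}(i), the enlarged set $V(T)$ is $(3j+1)$-tame in $D$. If this happens for every $j$, then (i) holds with $W:=V(T)$.

In the second outcome, stop and put $W:=V(T)\cup B$. This set is connected and $(3j-1)$-tame in $D$. Since $D$ is connected, every neighbor of $T_j$ in $D\setminus V(T)$ is an internal vertex of a link, and hence lies in $B$. So (ii) holds.
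\end{proof}

We now apply Lemma~\ref{lem:extend} repeatedly to partition the graph. The parts will be the nodes of a rooted tree. Every part counts as its own ancestor and descendant, and $D(P)$ denotes the union of all descendants of the part $P$.

\begin{lemma}\label{lem:partition}
Suppose $G$ is connected and has no odd $K_t$-minor. Then there are a partition of $V(G)$, a rooted tree on its parts, and for every part $P$ a set $\beta(P)$ of ancestors of $P$ with $P\in\beta(P)$, such that:
\begin{enumerate}[(a)]
\item $|\beta(P)|\le t$, and $\beta(P)\setminus\{P\}\subseteq\beta(P')$ if $P'$ is the parent of $P$;
\item every vertex of $N(D(P))$ lies in a part belonging to $\beta(P)$;
\item there are at most $3t$ bipartite sets such that every $2$-small subset of $D(P)$ meeting $P$ is contained in one of them;
\item if $Q$ is an ancestor of $P$ and $Q\notin\beta(P)$, then every path in $G[D(Q)]$ from $Q$ to $D(P)$ has length more than $1/t$.
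\end{enumerate}
\end{lemma}
\begin{proof}
We assign vertices to parts by a recursive procedure, during which existing parts may grow. A \emph{stage} is a pair $(D,K)$, where $D$ is a component of the unassigned vertices and $K$ is a set of parts. We write $L(D)$ for the set of parts meeting $N(D)$, and will always have $L(D)\subseteq K$. The first stage is $(V(G),\emptyset)$. We maintain the following invariant.
\begin{quote}
$(\ast)$ There is an odd clique expansion $(T_P)_{P\in L(D)}$ in $G-D$ with $P\cap N(D)\subseteq V(T_P)$ for every $P\in L(D)$.
\end{quote}
In particular $|L(D)|\le t-1$. At a stage $(D,K)$ we perform one of two steps.

\emph{Creation, if $K=L(D)$.} Apply Lemma~\ref{lem:extend} to $D$ and the expansion in $(\ast)$, and make the resulting set $W$ a new part $P$. Put $W_P:=W$, $D_P:=D$ and $\beta(P):=K\cup\{P\}$. The parent of $P$ is the last part created on the sequence of stages leading to $(D,K)$, if there is one. Continue with the stage $(D',K\cup\{P\})$ for every component $D'$ of $G[D\setminus W]$.

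To maintain $(\ast)$ in outcome (i) of the lemma, let $T_P$ be the new tree. In outcome (ii), $W$ contains all neighbors in $D$ of some tree $T_Q$, so $Q\notin L(D')$. We then obtain $T_P$ by attaching a spanning tree of $G[W]$ to $T_Q$ by an edge, and extend the coloring along the new edges. In both cases we keep only the trees indexed by $L(D')$.

\emph{Growth, if $K\ne L(D)$.} Choose $Q\in K\setminus L(D)$. Let $A$ be the set of vertices of $N(D)$ that lie in proper descendants of $Q$. Let $Z$ be the set of vertices of $D$ at distance at most $1/t$ from $A$ in $G[D\cup A]$; it may be empty. Take a forest of shortest paths from $A$ to the vertices of $Z$, with one root in $A$ in each component, and add every vertex of $Z$ to the part containing its root. Continue with the stage $(D',K\setminus\{Q\})$ for every component $D'$ of $G[D\setminus Z]$. Here $L(D')\subseteq L(D)$, and we maintain $(\ast)$ by adding each tree of the forest to the tree $T_P$ containing its root.

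Every step either shrinks $D$, or keeps $D$ and shrinks $K$. So the procedure ends with all vertices assigned. Along any sequence of successive stages, a part enters $K$ only when it is created, and leaves $K$ only when it is chosen in a growth step. This and $|L(D)|\le t-1$ give (a).

For (b), note that $D(P)\subseteq D_P$. Every vertex of $D_P\cup N(D_P)$ ends up in a descendant of $P$ or in a part of $L(D_P)$, and $L(D_P)\subseteq\beta(P)$.

For (c), observe that $P$ grows only when a proper ancestor of $P$ is chosen. This ancestor was in $K$ when $P$ was created, so it belongs to $L(D_P)$. Hence $P$ grows at most $t-1$ times along any sequence of successive stages. The roots in a growth step were assigned earlier in the same sequence. By induction, every vertex of $P$ is therefore joined to $W_P$ by a path in $G[P]$ of length at most $(t-1)/t$. Consequently every $2$-small subset of $D(P)$ meeting $P$ extends to a $3$-small subset of $D_P$ meeting $W_P$. As $W_P$ is $3t$-tame in $D_P$, we obtain (c).

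For (d), note that $Q$ was chosen in a growth step on the sequence of stages leading to the creation of $P$. Let $D,A,Z$ be the sets of that step. Then $D(P)\subseteq D\setminus Z$. Since $Q\notin L(D)$, the part $Q$ never contains a vertex of $D\cup N(D)$. Consider a path in $G[D(Q)]$ from $Q$ to $D(P)$, and let $u$ be its last vertex outside $D$. Then $u\in N(D)\cap D(Q)$ and $u\notin Q$, so $u\in A$. The subpath starting at $u$ lies in $G[D\cup A]$ and ends in $D\setminus Z$. Its length is thus more than $1/t$.
\end{proof}

\begin{lemma}\label{lem:cover}
Suppose $G$ has no odd $K_t$-minor, and let $\mathcal S$ be a family of $1$-small sets. Then there is a family of bipartite sets such that every member of $\mathcal S$ is contained in one of them, and every vertex lies in at most $15t^4$ of them.
\end{lemma}
\begin{proof}
We may assume that $G$ is connected, and apply Lemma~\ref{lem:partition}. For a connected set $S$, let $P$ be a part meeting $S$ that is closest to the root. By (b) we have $S\subseteq D(P)$, so $P$ is unique. We call it the \emph{top} of $S$.

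We prove the following by induction on $k$. The lemma is the case of the whole tree and $k=t$.
\begin{quote}
Let $\mathcal T$ be a subtree with $|\beta(P)\cap\mathcal T|\le k$ for all $P\in\mathcal T$, and let $\mathcal S$ be a family of $1$-small sets with tops in $\mathcal T$. Then there is a family of bipartite subsets of $\bigcup\mathcal S$ such that every member of $\mathcal S$ is contained in one of them, and every vertex lies in at most $15kt^3$ of them.
\end{quote}
For $k=0$ there is nothing to prove, as $P\in\beta(P)$. Let $k\ge1$, and write $\beta'(P):=\beta(P)\cap\mathcal T$. We select \emph{leaders} in $\mathcal T$ from the top down. The root of $\mathcal T$ is a leader. Another part $P\in\mathcal T$ is a leader if $\beta'(P)\cap\beta'(P')=\emptyset$, where $P'$ is the nearest leader above $P$.

For a leader $P$ and $Q\in\beta'(P)$, let $\mathcal S(P,Q)$ consist of those $S\in\mathcal S$ with $S\subseteq D(P)$ for which $G[D(Q)]$ has a path of length at most $1$ from $S$ to $Q$. Adding this path to $S$ gives a $2$-small subset of $D(Q)$ meeting $Q$. So by (c), there are at most $3t$ bipartite sets such that each member of $\mathcal S(P,Q)$ lies in one of them. We intersect these sets with $\bigcup\mathcal S(P,Q)$ and put them into our family.

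\paragraph{Claim.} For every vertex $v$, there are at most $5t$ leaders $P$ such that $v\in\bigcup\mathcal S(P,Q)$ for some $Q\in\beta'(P)$.
\begin{proof}[Subproof]
All such leaders are ancestors of the part containing $v$. Let $P_1$ be the highest, with $v\in\bigcup\mathcal S(P_1,Q)$. Let $P_1,\ldots,P_m$ be all leaders on the tree path from $P_1$ down to the part containing $v$, in this order. There is a path $R$ of length at most $2$ in $G[D(Q)]$ from $v$ to $Q$.

For $2\le i\le m$, let $u_i$ be the first vertex of $R$ outside $D(P_i)$. By (b), it lies in a part $Q_i\in\beta(P_i)$. This part is a descendant of $Q$ and an ancestor of $P_i$, so $Q_i\in\beta'(P_i)$. If $Q_i$ were an ancestor of $P_{i-1}$, then (a) would give $Q_i\in\beta'(P_{i-1})$, which is impossible as $P_i$ is a leader. Hence $u_i\in D(P_{i-1})$, and $u_m,\ldots,u_2$ occur on $R$ in this order.

For $2\le i\le m-2$, the subpath of $R$ from $u_{i+2}$ to $u_i$ joins $D(P_{i+1})$ to $Q_i$ within $D(P_i)\cup\{u_i\}\subseteq D(Q_i)$. Since $P_{i+1}$ is a leader, $Q_i\notin\beta(P_{i+1})$. By (d), the subpath has length more than $1/t$. Summing over even $i$ gives $\lfloor(m-2)/2\rfloor<2t$, so $m\le4t+1\le5t$.
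\end{proof}

So far, every vertex lies in at most $5t\cdot t\cdot3t=15t^3$ sets of our family. Call $S\in\mathcal S$ \emph{remaining} if it belongs to no $\mathcal S(P,Q)$. A set whose top is a leader $P$ belongs to $\mathcal S(P,P)$. So the top of a remaining set lies in a component $\mathcal C$ of the forest obtained from $\mathcal T$ by deleting the leaders. Let $\mathcal S_{\mathcal C}$ be the family of remaining sets with top in $\mathcal C$, and let $P_{\mathcal C}$ be the leader that is the parent of the root of $\mathcal C$. For every $P\in\mathcal C$, the set $\beta'(P)$ meets $\beta'(P_{\mathcal C})$, which is disjoint from $\mathcal C$. Thus $|\beta(P)\cap\mathcal C|\le k-1$, and we can apply the induction hypothesis to $\mathcal C$ and $\mathcal S_{\mathcal C}$. We add all resulting sets to our family.

It now suffices to show that the sets $\bigcup\mathcal S_{\mathcal C}$ are pairwise disjoint. Suppose that $S\in\mathcal S_{\mathcal C}$ and $S'\in\mathcal S_{\mathcal C'}$ share a vertex $v$, where $\mathcal C\ne\mathcal C'$. Both tops are ancestors of the part containing $v$, so we may assume that the top of $S'$ is an ancestor of the top of $S$. As it is neither in $\mathcal C$ nor a leader, it is a proper ancestor of $P:=P_{\mathcal C}$. Hence $S\subseteq D(P)$ and $S'\not\subseteq D(P)$. So $G[S']$ has a path of length at most $1$ from $v$ whose last vertex, and no other, is outside $D(P)$. By (b), that vertex lies in a part $Q\in\beta(P)$. Since $Q$ lies between the top of $S'$ and $P$ in the tree, $Q\in\beta'(P)$. The path lies in $G[D(Q)]$, so $S\in\mathcal S(P,Q)$, a contradiction.
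\end{proof}

With this cover in hand, we turn to the rounding.

\begin{proof}[Proof of Theorem~\ref{thm:round}]
First put into $F$ every vertex and edge $z$ with $x(z)>1/30$. The required inequality is trivial for these. Let $G_0$ be obtained from $G$ by deleting them, and give every edge $e=uv$ of $G_0$ the length
\[
\ell(e):=15\Big(x(e)+\frac{x(u)+x(v)}2\Big)\le1.
\]
Every odd cycle of $G_0$ has length at least $15$, and the closed balls of radius $1/2$ in $G_0$ are $1$-small. Let $U_1,\ldots,U_n$ be the bipartite sets which Lemma~\ref{lem:cover} provides for $G_0$ and these balls, and put $s:=15t^4$. For $v\in V(G_0)$ define
\[
d_i(v):=\min\big\{1/2,\ \dist_{G_0}(v,V(G_0)\setminus U_i)\big\},
\]
where the distance is infinite if there is no path. Then $|d_i(u)-d_i(v)|\le\ell(e)$ for every edge $e=uv$. Moreover, $d_i(v)=0$ if $v\notin U_i$, and $d_i(v)=1/2$ for at least one $i$.

Let $\lambda:=4\ln(s+1)$, and let $\xi_1,\ldots,\xi_n$ be independent random variables with density $\varphi(r)=\lambda e^{-\lambda r}/(1-e^{-\lambda/4})$ on $[0,1/4]$. On this interval $\varphi(r)=\lambda(\mathbb P(\xi_i\ge r)+1/s)$. Hence for all $a\in\mathbb R$ and $y\ge0$,
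\begin{equation}\label{eq:shift}
\mathbb P(a\le\xi_i\le a+y)\le\lambda y\big(\mathbb P(\xi_i\ge a)+1/s\big).
\end{equation}
Call $f_i(v):=d_i(v)+\xi_i$ the \emph{score} of $i$ at $v$. Let $i(v)$ be the index with the highest score, which is almost surely unique. Let $\mu(v)$ be the difference between the highest and the second highest score, with $\mu(v):=\infty$ if $n=1$. The highest score is at least $1/2$, whereas $f_i(v)\le1/4$ if $v\notin U_i$. So $v\in U_{i(v)}$. For each of the at most $s$ indices $i$ with $v\in U_i$, condition on all $\xi_j$ with $j\ne i$ and apply \eqref{eq:shift} with $a=\max_{j\ne i}f_j(v)-d_i(v)$. This gives
\begin{equation}\label{eq:margin}
\mathbb P(\mu(v)\le y)\le\lambda y\sum_{i:\,v\in U_i}\big(\mathbb P(i(v)=i)+1/s\big)\le2\lambda y.
\end{equation}

Now add to $F$ every vertex $v$ of $G_0$ with $\mu(v)\le30x(v)$, and every edge $e=uv$ of $G_0$ with $\min\{\mu(u),\mu(v)\}\le30x(e)$. By \eqref{eq:margin}, a vertex or edge $z$ is added with probability at most $120\lambda x(z)$. Since $s+1\le t^7$, this is at most $3360(\ln t)x(z)$.

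To see that $F$ meets every odd cycle, let $e=uv$ be an edge of $G_0$ with $e,u,v\notin F$. Then $\mu(u)>15x(u)+15x(e)$ and $\mu(v)>15x(v)+15x(e)$, so $\mu(u)+\mu(v)>2\ell(e)$. If $i:=i(u)$ and $j:=i(v)$ were different, we would have
\[
\mu(u)+\mu(v)\le f_i(u)-f_j(u)+f_j(v)-f_i(v)\le2\ell(e).
\]
Hence $i(u)=i(v)$. Every cycle of $G$ avoiding $F$ therefore lies in a single bipartite graph $G_0[U_i]$, and so is even.
\end{proof}

\section{Proofs of Theorem~\ref{thm:main} and the Corollaries}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (i), let $x$ attain $\tau^*(G,w)$, and extend it by zero on the vertices. The set $F$ of Theorem~\ref{thm:round} almost surely consists of edges only, and its expected weight is at most $3360(\ln t)\tau^*(G,w)$.

For (ii), we may assume that $t$ is large, since $\gap(G)\ge1$. We use the deletion argument of Erd\H{o}s~\cite{erdos}. Let $g:=\lfloor\frac12\log_{200}t\rfloor$, and consider the binomial random graph on $\{1,\ldots,t\}$ with edge probability $200/t$. In a fixed $2$-coloring of the vertices, the expected number of monochromatic edges is at least $50(t-2)\ge49t$. By Chernoff's bound, it is less than $24t$ with probability at most $e^{-6t}$. The expected number of cycles with at most $g$ edges is at most $200^g\le\sqrt t$. So with probability tending to $1$, every $2$-coloring has at least $24t$ monochromatic edges, there are at most $t$ such short cycles, and there are at most $200t$ edges. Deleting an edge from each short cycle leaves a graph $H$ of girth more than $g$, with at most $200t$ edges, from which at least $23t$ edges must be removed to make it bipartite.

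Let $T_1,\ldots,T_t$ be an odd $K_t$-expansion in $G$ with coloring $c$. For every $ij\in E(H)$, choose an edge $e_{ij}$ between $T_i$ and $T_j$ that breaks $c$. Give weight $1$ to the edges $e_{ij}$, weight $23t$ to the edges of the trees, and weight $0$ to all other edges. Every odd cycle of $H$ extends through the trees to a cycle of $G$ in which an odd number of edges break $c$, and such a cycle is odd. Hence $\tau(G,w)\ge23t$.

Conversely, a cycle of $G$ consisting of edges of positive weight contracts to a non-empty closed trail in $H$, so it contains more than $g$ of the edges $e_{ij}$. We may therefore take $x=1/g$ on the edges $e_{ij}$, $x=0$ on the trees and $x=1$ elsewhere. This shows $\tau^*(G,w)\le200t/g$, and thus $\gap(G)\ge23g/200=\Omega(\log t)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:alg}]
We may assume $t\le|V(G)|+2$. A shortest odd cycle can be found in polynomial time, so the ellipsoid method finds an optimal fractional solution $x$, supported on the edges or on the vertices as required. It remains to check that the set $F$ of Theorem~\ref{thm:round} can be sampled efficiently.

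In Lemma~\ref{lem:link}, the set $B$ is read off from the block of $G'$ containing $e$. We start with $Y=e$ and replace $Y$ by $Y'$ for as long as $Y'$ is admissible. By \eqref{eq:parity}, testing admissibility requires only one shortest path for each pair of vertices. The procedure of Lemma~\ref{lem:partition} has at most $(t+1)|V(G)|$ stages, and Lemma~\ref{lem:cover} is applied to at most $|V(G)|$ balls. All bipartite sets involved are described explicitly in the proofs, and the digits of the $\xi_i$ can be generated as the comparisons require them.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:frac}]
Apply Theorem~\ref{thm:round} with $x=1/g$ on the vertices and $x=0$ on the edges, and put $\varepsilon:=3360(\ln t)/g\le1/2$. A uniformly random side of a bipartition of $G-F$ is an independent set containing each vertex with probability at least $(1-\varepsilon)/2$. So the fractional chromatic number is at most $2/(1-\varepsilon)\le2+4\varepsilon$.
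\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{abraham} I. Abraham, C. Gavoille, A. Gupta, O. Neiman and K. Talwar. Cops, robbers, and threatening skeletons: padded decomposition for minor-free graphs. \emph{SIAM J. Comput.} 48 (2019).
\bibitem{acmm} A. Agarwal, M. Charikar, K. Makarychev and Y. Makarychev. $O(\sqrt{\log n})$ approximation algorithms for Min UnCut, Min 2CNF deletion, and directed cut problems. \emph{STOC 2005}, 573--581.
\bibitem{alev} V. L. Alev and L. C. Lau. Approximating unique games using low diameter graph decomposition. arXiv:1702.06969, 2017.
\bibitem{andreae} T. Andreae. On a pursuit game played on graphs for which a minor is excluded. \emph{J. Combin. Theory Ser. B} 41 (1986), 37--47.
\bibitem{chang} H.-C. Chang, J. Conroy, H. Le, L. Milenkovi\'c, S. Solomon and C. Than. Shortcut partitions in minor-free graphs: Steiner point removal, distance oracles, tree covers, and more. \emph{SODA 2024}.
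\bibitem{conroy} J. Conroy and A. Filtser. How to protect yourself from threatening skeletons: optimal padded decompositions for minor-free graphs. arXiv:2504.00278, 2025.
\bibitem{dhk} E. D. Demaine, M. Hajiaghayi and K. Kawarabayashi. Decomposition, approximation, and coloring of odd-minor-free graphs. \emph{SODA 2010}, 329--344.
\bibitem{erdos} P. Erd\H{o}s. Graph theory and probability. \emph{Canad. J. Math.} 11 (1959), 34--38.
\bibitem{gvy} N. Garg, V. V. Vazirani and M. Yannakakis. Approximate max-flow min-(multi)cut theorems and their applications. \emph{SIAM J. Comput.} 25 (1996), 235--251.
\bibitem{geelen} J. Geelen, B. Gerards, B. Reed, P. Seymour and A. Vetta. On the odd-minor variant of Hadwiger's conjecture. \emph{J. Combin. Theory Ser. B} 99 (2009), 20--29.
\bibitem{guenin} B. Guenin. A characterization of weakly bipartite graphs. \emph{J. Combin. Theory Ser. B} 83 (2001), 112--168.
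\bibitem{kpr} P. Klein, S. A. Plotkin and S. Rao. Excluded minors, network decomposition, and multicommodity flow. \emph{STOC 1993}, 682--690.
\bibitem{mpx} G. L. Miller, R. Peng and S. C. Xu. Parallel graph decompositions using random shifts. \emph{SPAA 2013}, 196--203.
\bibitem{openai} OpenAI. Constant-factor hardness of Min-UnCut. Preprint, \url{https://github.com/openai/math}, 2026.
\bibitem{seymour} P. D. Seymour. The matroids with the max-flow min-cut property. \emph{J. Combin. Theory Ser. B} 23 (1977), 189--222.
\bibitem{steiner} R. Steiner. Asymptotic equivalence of Hadwiger's conjecture and its odd minor-variant. \emph{J. Combin. Theory Ser. B} 155 (2022), 45--51.
\bibitem{steiner2} R. Steiner. Improved bound for improper colorings of graphs with no odd clique minor. arXiv:2203.02766, 2022.
\end{thebibliography}

\end{document}
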